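\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\td}{\tilde{\partial}}
\newcommand{\tl}{\tilde{\ell}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}_x}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for the Inviscid Primitive Equations]
{Non-uniqueness of Smooth Solutions of the Inviscid Primitive Equations with Rotation}
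\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The inviscid primitive equations (PEs) of the oceans and the atmosphere are known to be ill-posed in Sobolev spaces and to form singularities in finite time. These results do not decide whether a smooth solution, while it exists, is determined by its initial data. We show that in the presence of rotation it is not. For every nonzero Coriolis parameter we construct an arbitrarily small $C^\infty$ shear flow from which infinitely many $C^\infty$ solutions of the unforced inviscid PEs emanate. These solutions follow the inertial oscillation of the shear flow up to any prescribed time in a fixed interval, and then start to depend on the horizontal variable. All their derivatives remain bounded through the branching time. The proof is a convex integration scheme that converges in $C^\infty$. Its building blocks are short pressure pulses, which grow by a Kelvin-Helmholtz type instability and decay once the Coriolis force has turned the velocity profile.
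\end{abstract}

\maketitle

\section{introduction}
The $3D$ primitive equations (PEs) for the horizontal velocity $\mathcal V=(u,v)$, the vertical velocity $w$, the temperature $T$ and the pressure $p$ read
\begin{align}
&\mathcal V_t+\mathcal V\cdot\nabla\mathcal V+w\mathcal V_z-\nu_h\nabla^2\mathcal V-\nu_z\mathcal V_{zz}+\Omega\mathcal V^\perp+\nabla p=0,\label{PE1}\\
&T_t+\mathcal V\cdot\nabla T+wT_z-\kappa_h\nabla^2T-\kappa_zT_{zz}=0,\\
&p_z+T=0,\qquad \nabla\cdot\mathcal V+w_z=0.\label{PE3}
\end{align}
Here $(x,y,z)\in\T^2\times[0,1]$ with $\T=\mathbb R/\mathbb Z$, $\nabla=(\partial_x,\partial_y)$, $\mathcal V^\perp=(-v,u)$, and $\Omega$ is the Coriolis parameter. Strong solutions are global and unique when all viscosities and diffusivities are positive \cite{CT07}, and horizontal dissipation alone is enough \cite{CLT16}. This paper concerns the inviscid PEs, in which these four coefficients vanish.

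For $\Omega=0$, the inviscid PEs are linearly \cite{RE09} and nonlinearly \cite{HN16} ill-posed in Sobolev spaces, and smooth solutions can blow up \cite{CINT15,W15}. Ibrahim, Lin and Titi \cite{ILT21} extended both conclusions to $\Omega\neq0$. See \cite{BCE24} for ill-posedness with stratification and \cite{CIL21,CIQ26} for the structure of the singularities. Local existence and uniqueness hold for analytic data \cite{GILT22,KTVZ11} and, in $2D$ without rotation, under the local Rayleigh condition \cite{BR99,MW12}. At the other end of the regularity scale, convex integration produces infinitely many weak solutions \cite{BMT23,BMT26,CM17}.

The ill-posedness results concern the dependence of a solution on its data. They say nothing about uniqueness, and for linear equations with analytic coefficients Holmgren's theorem gives uniqueness however unstable the Cauchy problem may be. It has been natural to expect the same of smooth solutions of the inviscid PEs. For instance, the reduction in \cite{ILT21} uses the principle that a smooth solution inherits the symmetries of its data.

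We prove that smooth solutions are not unique when $\Omega\ne0$. It is enough to work with the system studied in \cite{ILT21}, which describes the solutions of the inviscid PEs with $T=0$ that do not depend on $y$:
\begin{align}
&u_t+uu_x+wu_z-\Omega v+p_x=0,\label{R1}\\
&v_t+uv_x+wv_z+\Omega u=0,\\
&p_z=0,\qquad u_x+w_z=0,\\
&w|_{z=0,1}=0,\qquad u,v,w,p\ \text{ have period $1$ in }x.\label{R4}
\end{align}
Theorem \ref{main} below gives a shear flow from which a continuum of $C^\infty$ solutions of \eqref{R1}--\eqref{R4} emanate. We are not aware of an earlier example of two classical solutions of the inviscid PEs with the same data. The closest earlier result that we know is due to M\'etivier \cite{M93}, who showed by specially designed examples that Holmgren's theorem fails for nonlinear analytic systems; see \cite{A83} for linear equations with smooth coefficients. For the Navier--Stokes equations, the non-unique solutions of \cite{CDP25,CP25} are smooth away from the branching time but singular at it. Ours are smooth through it.

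Let us describe the proof. Once the pressure is given, each particle solves an ordinary differential equation, and \eqref{R1}--\eqref{R4} reduces to one scalar equation, which says that the layers of fluid fill the channel. Our datum contains a sequence of smaller and smaller wiggles. As the Coriolis force turns the profile, each wiggle becomes neutrally stable at a known time. Near that time the linearized equation has a short-wave approximate solution that grows from a negligible amplitude and then decays. Such a pulse is accurate to every order, so the errors that limit the regularity in the usual convex integration schemes are absent. The pulse leaves behind a change in the Reynolds stress $\int uv\,dz$. Rotation converts this change into a force in the $x$ direction, and we use that force to cancel the error of the previous step.

Several ingredients have precedents. The description by layers is that of \cite{BR99,Z80}. Gaussian approximate solutions at a sign change of a growth rate go back to H\"ormander \cite{H60}, and the lasting effect of a wave on resonant particles is the quasilinear diffusion of plasma physics \cite{DP62}. Cancelling errors by the quadratic effect of oscillations is the method of \cite{DS13}, and we use temporal correctors in the spirit of \cite{CL22}. Pulses that are amplified by shear and then damped by viscosity produce stresses in the forced Navier--Stokes blowup presented in \cite{LR26}. Expansions of increasing depth, with a slowly increasing regularity index, appear in \cite{ABC26}. No result of these papers is needed below.

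The paper is organized as follows. In section 2 we state the theorem, construct the datum, and reduce the proof to one iteration step. Section 3 describes how the layers respond to an oscillating pressure. In section 4 we construct the pulses and compute their mean effect. Section 5 proves the iteration step, and section 6 contains concluding remarks.

\section{non-uniqueness of solutions}
For data $(u_0,v_0)$ that depend only on $z$, system \eqref{R1}--\eqref{R4} has the global solution
\begin{equation}\label{inertial}
u-iv=e^{i\Omega t}\big(u_0(z)-iv_0(z)\big),\qquad w=p=0,
\end{equation}
which we call the inertial oscillation.

\begin{theorem}\label{main}
There is an absolute constant $\cT_0>0$ with the following property. For every $\Omega\neq0$ there exist $u_0,v_0\in C^\infty([0,1])$, with $u_0'>0$ on $(0,1]$, such that for every $t_*\in[0,\cT_0/|\Omega|)$ system \eqref{R1}--\eqref{R4} has a solution
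\[
(u,v,w,p)\in C^\infty\big([0,\cT_0/|\Omega|]\times\T\times[0,1]\big)
\]
which coincides with \eqref{inertial} for $0\le t\le t_*$, and whose velocity $(u,v)$ is non-constant in $x$ at a sequence of times decreasing to $t_*$.

Moreover, for any $r\in\mathbb N$, the datum can be taken arbitrarily small in $C^r$. For a given datum and $t_*$, the solution can be taken arbitrarily close to \eqref{inertial} in $C^r$.
\end{theorem}

\begin{remark}
These solutions also solve the $3D$ inviscid PEs \eqref{PE1}--\eqref{PE3}. Being smooth, they conserve energy and satisfy every local conservation law of the system. After a rotation of the horizontal plane by $\pi/2$, they are smooth solutions that depend on $y$ although their data do not. So the preservation of symmetries used in \cite{ILT21} must be assumed, or obtained from a uniqueness class such as that of analytic solutions.
\end{remark}

If $(u,v,w,p)$ is a solution with $\Omega=1$ and $M\in\mathbb N$, then
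\[
\big(|\Omega|M^{-1}u,\ \Omega M^{-1}v,\ |\Omega|w,\ \Omega^2M^{-2}p\big)(|\Omega|t,Mx,z)
\]
is a solution with parameter $\Omega$. We may therefore take $\Omega=1$, and the smallness of the datum follows by taking $M$ large.

Before proving the theorem, we reduce the system to a scalar equation. Let $\cT>0$, and then $c_0>0$, be sufficiently small absolute constants, and put $\cT_0=\cT/2$. Let $P(t,x)$ be smooth on $(-\infty,3\cT]\times\T$ with $\|P\|_{C^{10}}\le2c_0$. For $\xi\in\mathbb C$ with $|\xi|\le1$, let $X(t,x_0;\xi)$ solve
\begin{equation}\label{ODE}
X_{tt}+X-x_0=-\Im\xi-P(t,X),\qquad X|_{t=0}=x_0,\quad X_t|_{t=0}=\Re\xi .
\end{equation}
The map $x_0\mapsto X$ is a diffeomorphism. Denote its inverse by $Y(t,x;\xi)$, and set
\[
u=X_t(t,Y;\xi),\qquad v=-\Im\xi-(x-Y),\qquad h=Y_x=1+v_x,\qquad L=\partial_t+u\partial_x .
\]
We call these fields the \emph{layer} $\xi$. They satisfy $u-iv=\xi$ at $t=0$, and
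\begin{equation}\label{layer}
Lu-v+P=0,\qquad Lv+u=0,\qquad LY=0,\qquad h_t+(hu)_x=0.
\end{equation}
We describe the datum by a curve $\xi(\ell)=\ell+iV(\ell)$, $0<\ell\le e^{-1}$, and a finite measure $\fm$ in $\ell$ with smooth positive density. Let $\ell(z)$ be the inverse of the function $\ell\mapsto\fm((0,\ell))/|\fm|$, and put
\begin{equation}\label{F}
u_0(z)-iv_0(z)=\xi(\ell(z)),\qquad \F[P](t,x)=\int\big(x-Y(t,x;\xi(\ell))\big)\,d\fm(\ell).
\end{equation}

\begin{lemma}\label{reduction}
Suppose that $u_0,v_0\in C^\infty([0,1])$ and that $\F[P]$ is independent of $x$ for $0\le t\le\cT_0$. Then \eqref{R1}--\eqref{R4} has a smooth solution on $[0,\cT_0]$ with data $(u_0,v_0)$ and
\[
p_x(t,x)=P(t,x+r(t))-\int_\T P(t,\cdot)\,dx,
\]
where $r''+r=-\int_\T P\,dx$ and $r(0)=r'(0)=0$.
\end{lemma}
\begin{proof}
The function $X-r$ solves \eqref{ODE} with $P$ replaced by the stated $p_x$, which has zero mean. This replacement keeps $\F$ independent of $x$, so we may assume $P=p_x$. Label the layers by $z_0\in[0,1]$ through $\xi=\xi(\ell(z_0))$, and put $Z(t,x,z_0)=\int_0^{z_0}h\,dz_0'$. Since $h>0$ and $\partial_x\F[P]=0$, the map $z_0\mapsto Z$ is a diffeomorphism of $[0,1]$. At the point $(t,x,Z)$ define the velocity to be $(u,v,LZ)$. Then $w=0$ on the boundary. In the variables $(t,x,z_0)$ the material derivative is $L$ and the divergence is $(h_t+(hu)_x)/h$. The claim follows from \eqref{layer}.
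\end{proof}

Next we construct the pieces of the datum. Fix an even function $0\le\Phi\in C_c^\infty(-1,1)$ with
\begin{equation}\label{Phi}
\int\Phi=1,\qquad \Phi(0)>0,\qquad\Phi''(0)<0,\qquad \int_{\mathbb R}\frac{\Phi(0)-\Phi(a)}{a^2}\,da=0 .
\end{equation}
To find one, take an even bump with a nondegenerate global maximum at $0$, add a suitable positive multiple of an even bump supported away from $0$, and normalize. For integers $m\ge10$ and $\Lambda$ large, set
\begin{equation}\label{param}
\begin{gathered}
b=1000m,\qquad N=10^5m^2,\qquad \Delta=\Lambda^{-20},\qquad\delta=\Lambda^{-21},\qquad R=\Lambda^{200},\\
\mu=2\pi\Lambda^{50},\qquad \eps=\Lambda^{-b},\qquad d=\eps R/\Delta,\qquad\lambda=\mu/\eps\in2\pi\mathbb N.
\end{gathered}
\end{equation}
For integers $1\le k\le3\cT/(2\Delta)$ let
\[
s_k=k\Delta,\qquad \ell_k=d+k\eps R,\qquad\Gamma_k(a)=a+i\big(a^3-(-1)^ka\big).
\]
Since $s_k$ is small, the arc $e^{-is_k}\Gamma_k([-1,1])$ lies on the graph of a function $V_k\in C_c^\infty(-2,2)$ whose derivatives are bounded by absolute constants, independent of $\cT$. In particular $|V_k'|\le C_*$. Let $\fm_k$ be the image of the measure $\delta\Phi(a)\,da$ under $a\mapsto\ell_k+\eps\Re(e^{-is_k}\Gamma_k(a))$, and let $d\fm_*=d\ell/(\ell\log^2\ell)$, which has mass one.

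We say that $(V,\fm)$ \emph{contains the block} $(\Lambda,m)$ if $V(0^+)=0$, $|V'|\le C_*$, $|\xi|\le1$, $1\le|\fm|\le2$, and
\begin{equation}\label{block}
V(\ell)=\sum_k\eps V_k\Big(\frac{\ell-\ell_k}{\eps}\Big),\qquad\fm=\fm_*+\sum_k\fm_k\qquad\text{on }[d/2,4d].
\end{equation}
Thus $\fm_k$ is carried by the layers $\xi=\ell_k+\eps e^{-is_k}\Gamma_k(a)$, with mass $\delta\Phi(a)\,da$.

Fix a Schwartz function $\varphi$, supported in $[0,\infty)$, with integral one and all higher moments zero. One may take $\hat\varphi(\zeta)=\exp(-(i\zeta)^{1/2}e^{-(i\zeta)^{-1/4}})$. Let $\mathcal S_\Lambda$ be convolution with $\Lambda^2\varphi(\Lambda t)\varphi(\Lambda x)$. There are absolute constants $C^\circ_j$ such that $\|\mathcal S_\Lambda f\|_{C^{10+j}}\le C^\circ_j\Lambda^j\|f\|_{C^{10}}$. We call $P$ \emph{$\Lambda$-regular} if $\|P\|_{C^{10+j}}\le C^\circ_j\Lambda^j$ for all $j\ge1$. We write $\osc f=\max_xf-\min_xf$. The following proposition is the iteration step.

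\begin{proposition}\label{step}
For every $m\ge10$ there is $\Lambda_*(m)$ with the following property. Let $\Lambda\ge\Lambda_*(m)$, and let $(V,\fm)$ contain the block $(\Lambda,m)$. Let
\[
0<t_2\le t_1-\Lambda^{-1},\qquad t_1\le\cT_0\le\cT'\le\cT.
\]
Suppose that $P$ is $\Lambda$-regular, $\|P\|_{C^{10}}\le c_0$, $P=0$ for $t\le t_1$, and
\[
\osc\F[P]\le\Lambda^{-N}\qquad\text{for }0\le t\le\cT'.
\]
Put $\Lambda'=\Lambda^{b+51}$ and $N'=10^5(m+1)^2$. Then there is a $\Lambda'$-regular function $P'$ such that
\begin{enumerate}
\item $P'=0$ for $t\le t_2$, and $\|P'-P\|_{C^m}\le\Lambda^{-N/4}$;
\item $\osc\F[P']\le(\Lambda')^{-N'}$ for $0\le t\le\cT'-\Lambda^{-1/2}$;
\item $\osc P'(t,\cdot)\ge\Lambda^{-N}$ for some $t\in(t_2,t_1)$.
\end{enumerate}
\end{proposition}

It is proved in sections 3--5. We first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $2(b\log\Lambda)^2\le\Lambda$ for $\Lambda\ge\Lambda_*(m)$. Let $m_0=10$, let $\Lambda_0\ge\Lambda_*(10)$ be large, and put $\Lambda_{n+1}=\Lambda_n^{b_n+51}$, where a subscript $n$ marks the parameters \eqref{param} of $(\Lambda_n,m_n)$. Set $m_{n+1}=m_n+1$ if $\Lambda_{n+1}\ge\Lambda_*(m_n+1)$, and $m_{n+1}=m_n$ otherwise. Then $\Lambda_n\ge\Lambda_*(m_n)$ and $m_n\to\infty$. The intervals $[d_n/2,4d_n]$ are disjoint. Define $(V,\fm)$ by \eqref{block} on each of them, and by $V=0$, $\fm=\fm_*$ elsewhere. The $n$-th block adds mass at most $\Lambda_n^{-1}$, so $(V,\fm)$ contains every block $(\Lambda_n,m_n)$.

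We check that the datum \eqref{F} is smooth at $z=0$. If $f$ is the density of $\fm$, then $\partial_z=|\fm|f^{-1}\partial_\ell$. Outside the intervals $[d_n,2d_n]$ this gives $|\partial_z^j\xi|\le C_j\ell|\log\ell|^{2j}$. On $[d_n,2d_n]$ we have $\eps_nf\ge\Lambda_n^{-221}$ and $|(\eps_n\partial_\ell)^j(\eps_nf)|\le C_j$. Hence $|\partial_z^j\xi|\le C_j\Lambda_n^{442j-b_n}$ for $j\geq1$, with $C_j$ independent of $n$. Since $b_n\to\infty$, every derivative tends to zero as $z\to0$. So $u_0,v_0\in C^\infty([0,1])$, and $u_0=\ell(z)$ has positive derivative on $(0,1]$.

Given $t_*\in[0,\cT_0)$, put $t^{(n)}=t_*+2/\Lambda_n$. Start from $P_{n_0}=0$ and $\cT'=\cT$ with $n_0$ large. Apply Proposition \ref{step} successively with $(\Lambda_n,m_n)$, $t_1=t^{(n)}$ and $t_2=t^{(n+1)}$. For large $n_0$ the conditions $\|P_n\|_{C^{10}}\le c_0$ and $\cT'\ge\cT_0$ persist. By (1) and $m_n\to\infty$, the functions $P_n$ converge in $C^\infty$ to a limit $P$ that vanishes for $t\le t_*$. By (2), $\F[P]$ is independent of $x$ on $[0,\cT_0]$. Lemma \ref{reduction} gives a smooth solution, and it equals \eqref{inertial} for $t\le t_*$.

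By (1) and (3), for each $n\ge n_0$ there is a time in $(t^{(n+1)},t^{(n)})$ at which
\[
\osc P\ge\Lambda_n^{-N_n}-2\sum_{j>n}\Lambda_j^{-N_j/4}>0 .
\]
At that time $p_x\not\equiv0$. If $(u,v)$ were independent of $x$ at all nearby times, then $w=0$ and \eqref{R1} would force the mean-zero function $p_x$ to vanish. This proves the dependence on $x$. Finally, $P\to0$ in $C^\infty$ as $n_0\to\infty$, so the solution tends to \eqref{inertial} in $C^\infty$.
\end{proof}

\section{response to an oscillating pressure}
In sections 3--5, $m$ is fixed, the hypotheses of Proposition \ref{step} hold, and $\Lambda$ is large. We write $f\prec\alpha$ if $|f|\le C_\theta\Lambda^\theta\alpha$ for every $\theta>0$. Constants may depend on $m$ and on the orders of the derivatives involved. They do not depend on $\Lambda$, $P$, $(V,\fm)$, $t_1$, $t_2$, $\cT'$, $\ell$ or $k$. Sizes such as $\alpha$ are always powers of $\Lambda$, up to constant factors.

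A function has \emph{frequency $\kappa$ and size $\alpha$} if its derivatives of each order $j$ are $\prec\alpha\kappa^j$; the size is $1$ if it is not mentioned. A function is \emph{negligible} if each of its derivatives is $O(\Lambda^{-K})$ for every $K$. We always have $\Lambda\le\kappa\le\Lambda^2$.

By \eqref{ODE}, the fields $u,v,h$ have frequency $\Lambda$ as functions of $(t,x,\xi)$. They are $O(c_0)$-close in $C^9$ to their values for $P=0$, which are $u-iv=e^{it}\xi$ and $h=1$. A superscript $0$ refers to the layer $\xi=0$, and $u_k,v_k$ to the layer $\xi=\ell_k$. Define $g(t,x)\in\mathbb C$ and $s(t,x)$ by
\[
u(t,x;\xi)=u^0(t,x)+\Re(g\xi)+O(|\xi|^2),\qquad g=|g|e^{is}.
\]
The function $s$ is the angle through which the profile has turned. It is $O(c_0)$-close to $t$ in $C^8$, so that $|s-t|\le\cT/8$, and $s=t$ for $t\le t_1$. We use $(s,x)\in[0,2\cT]\times\T$ as coordinates, and write $\td$ for the $x$-derivative at fixed $s$. The symbol $\partial_x$ still denotes the derivative at fixed $t$. Then
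\begin{equation}\label{coord}
\partial_x=\td+s_x\partial_s,\qquad L=\beta\partial_s+u\td,\qquad\beta:=Ls=1+O(c_0).
\end{equation}

For each $k$ we introduce a phase, a fast time and a rescaled label:
\[
S_k=\lambda Y(t,x;\ell_k),\qquad\tau=\mu^{1/2}(s-s_k),\qquad\tl=(\ell-\ell_k)/\eps .
\]
Since $\cT$ and $c_0$ are small, $\partial_\ell\,u(t,x;\xi(\ell))\ge1/2$. Hence, on the layer $\xi(\ell)$,
\begin{equation}\label{omega}
\omega_k:=LS_k=\partial_xS_k\,(u-u_k)=\mu\tl\,b_k,
\end{equation}
where $b_k\ge1/4$ is bounded and has frequency $\Lambda$ in $(t,x)$, uniformly in $\ell$. For $|\tl|\le1$ its $\tl$-derivatives have frequency $\Lambda$ as well. We call $\{|s-s_k|<\Delta/2\}$ the $k$-th \emph{slot}. The slots are disjoint, and much longer than $\mu^{-1/2}$.

We use two classes of functions, one for mean quantities and one for pulses:
\begin{align*}
f\in\cM_\kappa(\alpha)&\iff\partial_s^{j_1}\td^{j_2}f\prec\alpha\mu^{j_1/2}\kappa^{j_2}\quad\text{for all }j_1,j_2,\\
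q\in\cP^k_\kappa(\alpha)&\iff\tau^{j_3}\partial_s^{j_1}\td^{j_2}q\prec\alpha\mu^{j_1/2}\kappa^{j_2}\quad\text{for all }j_1,j_2,j_3.
\end{align*}
We write $\cM_\kappa$ and $\cP_\kappa^k$ when $\alpha=\Lambda^C$ for some unspecified constant $C$. Cutting off an element of $\cP^k_\kappa$ to the $k$-th slot changes it by a negligible function. The next lemma allows us to estimate sizes in the supremum norm only.

\begin{lemma}\label{interp}
If $f\in\cM_\kappa$ and $f\prec\alpha$, then $f\in\cM_\kappa(\alpha)$. The same holds for $\cP^k_\kappa$.
\end{lemma}
\begin{proof}
In the variables $(\mu^{1/2}s,\kappa x)$ we have $\|f\|_{C^j}\lesssim\|f\|_\infty^{1-j/J}\|f\|_{C^J}^{j/J}$, and $J$ can be taken arbitrarily large. For the weights use $|\tau^jf|=|f|^{1-1/J}|\tau^{jJ}f|^{1/J}$.
\end{proof}

Now replace $P$ by $P+G$, and write the new trajectories as $X+\eta(t,X)$. By \eqref{ODE},
\begin{equation}\label{eta}
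\cA\eta=-G(t,x+\eta)-\big[P(t,x+\eta)-P-P_x\eta\big],\qquad\cA:=L^2+1+P_x,
\end{equation}
with zero initial data. The inverse of $\cA$ is
\begin{equation}\label{duhamel}
\cA^{-1}f(t,x)=\int_0^t\mathcal G(t,t',x)\,f\big(t',X(t',Y(t,x))\big)\,dt',
\end{equation}
where $\mathcal G=t-t'+O((t-t')^3)$ has frequency $\Lambda$. The new inverse map takes the value $Y(t,x)$ at $x+\eta$. By the Lagrange inversion formula we have, as an identity of Taylor series in $G$,
\begin{equation}\label{taylor}
\F[P+G]-\F[P]\sim\sum_{j\ge1}\frac{(-1)^{j-1}}{j!}\,\partial_x^{j-1}\!\int h\eta^j\,d\fm\sim\sum_{l\ge1}\F_l(G,\dots,G).
\end{equation}
Here $\F_l$ is symmetric and $l$-linear, and we extend it to complex arguments. In particular $\F_1G=-\int h\cA^{-1}G\,d\fm$.

By \eqref{eta} and \eqref{taylor}, $\F_l$ is built from its arguments by finitely many operations of four kinds: products, $\partial_x$, multiplication by coefficients of frequency $\Lambda$ and polynomial size, and $\cA^{-1}$. One then integrates against $\fm$. Counting derivatives gives
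\begin{equation}\label{crude}
\F_l(G_1,\dots,G_l)\prec\lambda^l\alpha_1\cdots\alpha_l\qquad\text{if }\ \partial_x^jG_i\prec\lambda^j\alpha_i\ \text{ for all }i,j .
\end{equation}
This count uses only $\partial_x^jP\prec\lambda^{j-1}$ for $j\ge1$. So if $G$ has frequency $\lambda$ and size $\alpha\le\lambda^{-11}$, it applies at every point of the segment from $P$ to $P+G$. The Taylor remainder after degree $l$ is therefore $\prec(\lambda\alpha)^{l+1}$.

The main result of this section is that $\F_l$ respects the two classes.

\begin{lemma}\label{structure}
Let each of $G_1,\dots,G_l$ either belong to $\cM_\kappa$ or have the form $qe^{inS_k}$ with $q\in\cP_\kappa^k$ and $n\in\mathbb Z\setminus\{0\}$. For each $k$, let $n_k$ be the sum of the integers $n$ over the arguments with index $k$. Then $\F_l(G_1,\dots,G_l)$
\begin{enumerate}
\item belongs to $\cM_\kappa$ if all $n_k$ vanish;
\item belongs to $e^{in_kS_k}\cP^k_\kappa$ if exactly one $n_k$ is nonzero;
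\item is negligible otherwise.
\end{enumerate}
The same holds for $\int vh\cA^{-1}G_1\,d\fm$.
\end{lemma}
\begin{proof}
Fix a small $\theta>0$ and put $\rho=\Lambda^\theta$. Each of the four operations loses at most a power of $\Lambda$ in each $C^j$ norm, so negligible errors may be ignored. In particular we may cut off each $q$ to $|\tau|\le\rho$. With smooth cutoffs in $\tl$ at the scale $\rho\mu^{-1/2}$, split $\fm$ into pieces supported where $|\tl|\le2\rho\mu^{-1/2}$ for one index $k$, and a piece on which $|\omega_k|\gtrsim\rho\mu^{1/2}$ for all $k$. Below, the exponent $C$ does not depend on $\theta$ or on the number of derivatives.

\emph{Non-resonant layers.} Call $W$ an amplitude if $|\partial_s^{j_1}\td^{j_2}W|\lesssim\Lambda^C\mu^{j_1/2}\kappa^{j_2}$. Consider terms $W$, and terms $We^{inS_k}$ with $n\ne0$ and $W$ supported in $|\tau|\le\rho$. This collection is closed under the first three operations; a product of oscillating terms from different slots vanishes.

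If $W$ is an amplitude, so is $\cA^{-1}W$. Indeed, parametrize the trajectories in \eqref{duhamel} by $s$. Then $\td$ falls on $W$ only as $\td$, while $\partial_s$ falls on $W$ as $\td$ or produces a boundary term. For $n\neq0$ we have
\[
e^{-inS_k}\cA e^{inS_k}=-n^2\omega_k^2(1-\mathcal B),\qquad\mathcal B=\frac{2in\omega_kL+in(L\omega_k)+\cA}{n^2\omega_k^2}.
\]
By \eqref{omega}, $\mathcal B$ preserves supports and improves the bounds of an amplitude by a factor $\rho^{-1}$. For any $K$, a truncated Neumann series thus solves $\cA\eta=We^{inS_k}$ by a term of the same form, with a residual $O(\Lambda^{-K})$ in $C^K$. By \eqref{duhamel}, this term approximates $\cA^{-1}(We^{inS_k})$ to arbitrary order.

Harmonics add under products and are unchanged by the other operations. Hence the non-resonant piece satisfies (1)--(3).

\emph{Layers with $|\tl|\le2\rho\mu^{-1/2}$.} Let $\Sigma$ solve $L\Sigma=0$ with $\Sigma=S_k$ on $\{s=s_k\}$. Integrating \eqref{omega} along trajectories gives
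\begin{equation}\label{Psi}
S_k-\Sigma=\Psi:=\mu\tl(s-s_k)B,
\end{equation}
where $B\gtrsim1$, its $\tl$-derivatives are bounded, and all of these have frequency $\Lambda$ in $(s,x)$. Now call $W$ an amplitude if
\[
|\partial_s^{j_1}\td^{j_2}\partial_{\tl}^{j_3}W|\lesssim\Lambda^C(\rho\mu^{1/2})^{j_1+j_3}(\rho^2\kappa)^{j_2}.
\]
By \eqref{Psi}, an argument with index $k$ can be written as $(qe^{in\Psi})e^{in\Sigma}$, and $qe^{in\Psi}$ is an amplitude. Consider terms $We^{i(n\Sigma+n'S_{k'})}$ with $k'\ne k$, where $W$ is supported in $|s-s_{k'}|\le\rho\mu^{-1/2}$ if $n'\neq0$. They are again closed under the four operations, to arbitrary order. For $\cA^{-1}$, note that $e^{in\Sigma}$ commutes with $\cA$. We use \eqref{duhamel} if $n'=0$, and the Neumann series if $n'\ne0$, since $|\omega_{k'}|\gtrsim\mu R$. The coefficients of $\cA$ depend on $\tl$ only through $\xi$, and $\partial_{\tl}^j\xi=O(\eps)$ for $j\ge1$.

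It remains to integrate in $\tl$. The density of $\fm$ and the cutoff are amplitudes, and the total harmonic of $\Sigma$ is $n=n_k$. If $n_k=0$, the integral has the asserted form. Let $n_k\ne0$. The phase depends on $\tl$ only through $-n_k\Psi$, and
\[
|\partial_{\tl}\Psi|\gtrsim\mu^{1/2}|\tau|,\qquad|\partial_{\tl}^j\Psi|\lesssim\mu^{1/2}|\tau|\quad(j\ge1).
\]
Each integration by parts gains a factor $\rho/|\tau|$, so the integral is negligible for $|\tau|\ge\rho^2$. The region $|\tau|\le2\rho^2$ lies in the $k$-th slot, so terms with $n'\ne0$ vanish there. In that region we write $e^{in_k\Sigma}=e^{in_kS_k}e^{-in_k\Psi}$.

This proves (1)--(3) with a loss of at most $\rho^3$ for each derivative and each power of $\tau$. Since $\theta$ is arbitrary, the lemma follows. A factor $v$ is one more coefficient of frequency $\Lambda$.
\end{proof}

We also record bounds for a single layer. Let $q\in\cP^k_\kappa(\alpha)$, $n\ne0$ and $\eta=-\cA^{-1}(qe^{inS_k})$. Formula \eqref{duhamel} and the Neumann series give, respectively,
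\begin{align}
|\eta|+|L\eta|+\lambda^{-1}|\partial_x\eta|&\prec\alpha&&\text{for all }\ell,\label{one1}\\
|\eta|+|\omega_k|^{-1}|L\eta|+\lambda^{-1}|\partial_x\eta|&\prec\alpha\,\omega_k^{-2}&&\text{for }|\tl|\ge1.\label{one2}
\end{align}

\section{pulses}
Write $\hat f(\varrho)=\int f(a)e^{-i\varrho a}da$ and $\langle f\rangle_j=\int_0^\infty\varrho^j\hat f(\varrho)\,d\varrho$. Since $\Phi$ is even, Fourier inversion and \eqref{Phi} give $\langle\Phi\rangle_0=\pi\Phi(0)$,
\[
\langle\Phi\rangle_1=\int\frac{\Phi(0)-\Phi(a)}{a^2}\,da=0,\qquad c_\Phi:=\langle\Phi\rangle_2=-\pi\Phi''(0)>0 .
\]
Using $\widehat{af}=i\hat f'$, $\hat\Phi(0)=1$, $\hat\Phi'(0)=0$ and integration by parts, we find
\begin{equation}\label{moments}
\langle a\Phi\rangle_1=-i\pi\Phi(0),\qquad\langle a^3\Phi\rangle_1=0,\qquad\langle a\Phi\rangle_2=0,\qquad\langle a^3\Phi\rangle_2=2i .
\end{equation}
The identity $\langle\Phi\rangle_1=0$ says that the $k$-th wiggle is neutrally stable when $s=s_k$. The last identity in \eqref{moments} makes the growth rate change sign there. The first one is responsible for the mean effect.

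\begin{lemma}\label{linear}
There are functions $c_k,c_k',\gamma_k$ of $x$, of frequency $\Lambda$ and between two positive absolute constants, with the following property. Let $n\ge1$, let $q\in\cP^k_\kappa(\alpha)$ be supported in the $k$-th slot, and put
\[
\Xi=-e^{-inS_k}\cA^{-1}(qe^{inS_k}),\qquad I=\int h\Xi\,d\fm,\qquad I'=\int(v-v_k)h\Xi\,d\fm .
\]
Then $\F_1(qe^{inS_k})=Ie^{inS_k}$, and
\begin{equation}\label{I0}
I-\delta\mu^{-5/2}n^{-3}c_k(\partial_\tau+n\gamma_k\tau)q\in\cP^k_\kappa(\delta\mu^{-3}\kappa\alpha).
\end{equation}
If $n=1$, then also
\begin{equation}\label{I1}
-i\,\partial_xS_k\,I'-(-1)^k\delta\mu^{-1}c_k'q\in\cP^k_\kappa(\delta\mu^{-3/2}\alpha).
\end{equation}
\end{lemma}
\begin{proof}
By Lemmas \ref{interp} and \ref{structure}, it suffices to estimate supremum norms.

First we remove the layers outside the $k$-th wiggle. The measure $\fm-\fm_k$ has mass at most $2$, and density at most $1/d$ on $|\tl|\le R/2$. Since $|v-v_k|\lesssim\eps|\tl|$, the bounds \eqref{one1} and \eqref{one2} show that it contributes $\prec\alpha/R$ to $I$ and $\prec\eps\alpha/R$ to $I'$. These errors are admissible by \eqref{param}.

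The layers carrying $\fm_k$ have $|\xi|\lesssim d$, so their trajectories through $(t,x)$ stay within $O(d)$ of that of the layer $0$. By \eqref{omega},
\[
\omega_k=\mu h^0\Re\big(ge^{-is_k}\Gamma_k(a)\big)+O(\mu d).
\]
In \eqref{duhamel}, the phase at time $t'$ differs from that at time $t$ by $-n\int_{t'}^t\omega_k$. Put $g_1=h^0|g|$. Up to an error $\prec\delta\mu d\alpha$, the contribution of $\fm_k$ to $I$ is therefore
\begin{equation}\label{kernel}
-\delta h^0\int_0^t\mathcal G^0(t,t')\,q(t')\int\Phi(a)e^{-i\Re(Z\Gamma_k(a))}\,da\,dt',\qquad Z=n\mu\int_{t'}^tg_1e^{i(s-s_k)}dt'',
\end{equation}
where everything is evaluated along the trajectory of the layer $0$ through $(t,x)$.

Since $\arg Z$ is small, $\partial_a\Re(Z\Gamma_k)\ge|Z|/2$. So the inner integral and its derivatives in $Z$ decay rapidly as $|Z|\to\infty$. Hence only $t-t'\prec\mu^{-1}$ matters, and then only $\sigma:=s(t,x)-s_k\prec\mu^{-1/2}$. Put $\varrho=n\mu g_1(t,x)(t-t')$. In this range,
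\[
Z=\varrho\big(1+i\sigma+O_\prec(\mu^{-1})\big),\qquad q(t')=q-(t-t')L^0q+O_\prec(\mu^{-1}\alpha),
\]
where $O_\prec$ denotes a bound in the sense of $\prec$. The inner integral equals
\[
\hat\Phi(\varrho)+i\sigma\varrho\,\widehat{\Phi\Im\Gamma_k}(\varrho)+O_\prec(\mu^{-1}).
\]
Thus, up to an error $\prec\delta\mu^{-3}\alpha$, the expression \eqref{kernel} equals
\begin{align*}
&-\frac{\delta h^0}{(n\mu g_1)^2}\Big[\langle\Phi\rangle_1q+i\sigma\langle\Phi\Im\Gamma_k\rangle_2\,q-\frac{\langle\Phi\rangle_2}{n\mu g_1}L^0q\Big]\\
&\hskip1in=\frac{\delta h^0c_\Phi}{(n\mu g_1)^3}\Big[L^0q+\frac{2n\mu g_1}{c_\Phi}\sigma q\Big],
\end{align*}
by \eqref{moments}. By \eqref{coord}, $L^0q=\beta^0\mu^{1/2}\partial_\tau q+O_\prec(\kappa\alpha)$. Freezing the coefficients at $s=s_k$ proves \eqref{I0}, with
\[
c_k=\frac{h^0c_\Phi\beta^0}{g_1^3}\Big|_{s=s_k},\qquad\gamma_k=\frac{2g_1}{c_\Phi\beta^0}\Big|_{s=s_k}.
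\]

For $I'$, note that on the wiggle $v-v_k=\eps(p_1a+p_2\Im\Gamma_k(a))+O(\eps d)$. Here $p_1,p_2$ are real functions of $(t,x)$ of frequency $\Lambda$, bounded in $C^1$. Because $v=-\Im(e^{it}\xi)$ when $P=0$, we have $p_1=O(c_0)$ and $p_2=-1+O(c_0)$ in the slot. The same computation, to leading order only, gives
\begin{align*}
I'&=-\frac{\delta\eps h^0}{(\mu g_1)^2}\big\langle(p_1a+p_2\Im\Gamma_k)\Phi\big\rangle_1\,q+O_\prec(\delta\eps\mu^{-5/2}\alpha)\\
&=\frac{i\pi\Phi(0)\delta\eps h^0}{(\mu g_1)^2}\big(p_1-(-1)^kp_2\big)q+O_\prec(\delta\eps\mu^{-5/2}\alpha).
\end{align*}
Since $\partial_xS_k=\lambda(h^0+O(d))$ and $\lambda\eps=\mu$, this is \eqref{I1} with $c_k'$ the value of $\pi\Phi(0)|g|^{-2}((-1)^kp_1-p_2)$ at $s=s_k$.
\end{proof}

The operator $\partial_\tau+n\gamma_k\tau$ is onto and has a Gaussian in its kernel. The next lemma transfers both properties to $\F_1$. Fix a large integer $K'\ge N$, depending only on $m$, to be chosen in section 5.

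\begin{lemma}\label{inverse}
\textup{(a)} For $n\ge1$ and $f\in\cP^k_\kappa(\alpha)$ there is $r\in\cP^k_\kappa(\delta^{-1}\mu^{5/2}\alpha)$, supported in the $k$-th slot and linear in $f$, such that
\[
e^{-inS_k}\F_1(re^{inS_k})-f\in\cP^k_\kappa(\Lambda^{-K'}\alpha).
\]
\textup{(b)} There is a linear operator $\cQ_k$ with the following property. Let $\phi(x)$ have frequency $\kappa$ and size $\alpha$, and put $\alpha_1=(\mu^{3/2}/\delta)^{1/2}\alpha$. Then $\cQ_k\phi$ is supported in the $k$-th slot, and
\begin{gather*}
\cQ_k\phi-\Big(\frac{\mu^{3/2}}{2\delta c_k'}\Big)^{1/2}\Big(\frac{\gamma_k}{\pi}\Big)^{1/4}\phi\,e^{-\gamma_k\tau^2/2}\in\cP^k_\kappa(\kappa\mu^{-1/2}\alpha_1),\\
\F_1(e^{iS_k}\cQ_k\phi)\in e^{iS_k}\cP^k_\kappa(\Lambda^{-K'}\alpha_1).
\end{gather*}
\end{lemma}
\begin{proof}
The map $f\mapsto\int_0^\tau e^{-n\gamma_k(\tau^2-\tau'^2)/2}f(\tau',x)\,d\tau'$ is a right inverse of $\partial_\tau+n\gamma_k\tau$. It preserves $\cP^k_\kappa(\alpha)$. Indeed, the kernel is $O(e^{-c\tau^2})$ for $|\tau'|\le|\tau|/2$, while $f$ decays rapidly on the rest of the range. A derivative $\td$ brings down a factor $O_\prec(\kappa(1+\tau^2))$, and derivatives in $\tau$ are given by the equation.

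By \eqref{I0}, this map, followed by a cutoff to the slot, solves the equation in (a) up to an error that is smaller than $f$ by the factor $\kappa\mu^{-1/2}\le\Lambda^{-23}$. Repeating the construction $K'$ times proves (a). For (b), start from the displayed Gaussian, cut off to the slot. By \eqref{I0} its error is of size $\delta\mu^{-3}\kappa\alpha_1$, and we remove it by (a).
\end{proof}

We now compute the mean effect of a pulse. For real functions $\phi,\phi'$ of $x$, put
\[
Q_k(\phi,\phi')=2\Re\F_2\big(e^{iS_k}\cQ_k\phi,\ \overline{e^{iS_k}\cQ_k\phi'}\big).
\]
This is a symmetric bilinear form with values in $\cM_\kappa$, and $Q_k(\phi,\phi)$ is the mean part of $\F_2(G,G)$ for $G=2\Re(e^{iS_k}\cQ_k\phi)$.

Let $\cX(t;t',x,u,v)$ be the position at time $t$ of the solution of
\[
\dot x=u,\qquad\dot u=v-P(t,x),\qquad\dot v=-u
\]
whose state at time $t'$ is $(x,u,v)$. For $\psi\in C^\infty(\T)$ let $B_\psi=\psi(\cX)\cX_u$. For a function $\Theta(t,x)$, define $\cK\Theta$ by
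\begin{equation}\label{K}
\int_\T\psi\,\cK\Theta(t,\cdot)\,dx=-\int_0^t\!\int_\T\Theta(t',x)\,\partial_vB_\psi(t;t',x,u^0,v^0)\,dx\,dt' .
\end{equation}
Let $J=\partial_{x_0}X^0$. Changing variables to $x_0$ and integrating by parts, we get
\begin{equation}\label{K2}
\cK\Theta\big(t,X^0(t,x_0)\big)=\int_0^t\big(H_1\partial_x\Theta+H_0\Theta\big)\big(t',X^0(t',x_0)\big)\,dt',
\end{equation}
where, with the derivatives of $\cX$ evaluated on the layer $0$,
\[
H_1=\cX_u\cX_v\frac{J(t')^2}{J(t)^2},\qquad H_0=\frac1{J(t)}\partial_{x_0}\Big(\cX_u\cX_v\frac{J(t')}{J(t)}\Big)-\cX_{uv}\frac{J(t')}{J(t)} .
\]
The functions $\cX_u$, $\cX_v$, $\cX_{uv}$ solve $(\partial_t^2+1+P_x)Z=0$, $1$, $-P_{xx}\cX_u\cX_v$, respectively. All their initial data at $t'$ vanish, except that $\partial_t\cX_u=1$. Hence
\begin{equation}\label{H}
H_1=\tfrac12(t-t')^3+O((t-t')^4),\qquad H_0=O((t-t')^4).
\end{equation}
Both kernels are bounded in $C^4$ and have frequency $\Lambda$.

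\begin{lemma}\label{quadratic}
Let $\phi,\phi'$ have frequency $\kappa$ and sizes $\alpha,\alpha'$. There is $\Theta_k$, supported in the $k$-th slot, such that
\begin{gather}
\Theta_k-(-1)^k(\mu\gamma_k/\pi)^{1/2}e^{-\gamma_k\tau^2}\phi\phi'\in\cP^k_\kappa(\kappa\alpha\alpha'),\label{Thetak}\\
Q_k(\phi,\phi')-\cK\Theta_k\prec\Lambda^{-50}\alpha\alpha'\qquad\text{for }t\le\cT.\label{Qerr}
\end{gather}
\end{lemma}
\begin{proof}
After rescaling $\phi$ and $\phi'$ to the same size and polarizing, we may assume $\phi'=\phi$.

We begin with an exact identity for a real perturbation $G$. Mark the perturbed layers by a star, and let $\psi_1$ be a primitive of $\psi$ on $\mathbb R$. Then
\[
\int_\T\psi\,(Y-Y^*)\,dx=\int_\T\big(\psi_1(X^*)-\psi_1(X)\big)\,dx_0 .
\]
The perturbed dynamics differs only by the term $-G$ in $\dot u$. So the derivative of $\psi_1(\cX(t;t',\cdot))$ in $t'$, along a perturbed trajectory, is $-GB_\psi$. This gives
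\begin{equation}\label{exact}
\int_\T\psi\,\big(\F[P+G]-\F[P]\big)(t)\,dx=-\int_0^t\!\int_\T G\int h^*B_\psi(t;t',x,u^*,v^*)\,d\fm\,dx\,dt'.
\end{equation}

Now let $G=e^{iS_k}\cQ_k\phi$, whose amplitude has size $\alpha_1\lesssim\Lambda^{48}\alpha$. Let $\eta=-\cA^{-1}G$, and let $D$ denote the first variation in the direction $G$:
\[
Du=L\eta-u_x\eta,\qquad Dv=-h\eta,\qquad Dh=-\partial_x(h\eta).
\]
The quadratic part of \eqref{exact} yields
\begin{equation}\label{Qweak}
\int_\T\psi\,Q_k(\phi,\phi)\,dx=-2\Re\int_0^t\!\int_\T\overline G\;D\!\int hB_\psi\,d\fm\,dx\,dt'.
\end{equation}
Expand $B_\psi$ to first order in $(u,v)$ about $(u^0,v^0)$. On the layer $\xi$, the remainder is $O(\|\psi\|_{C^2}|\xi|^2)$ and its gradient is $O(\|\psi\|_{C^2}|\xi|)$. Use \eqref{one1} for $\ell\le4d$, where $|\xi|\lesssim d$, and \eqref{one2} for $\ell\ge4d$, where $|\omega_k|\gtrsim\lambda|\xi|$. The remainder then contributes to \eqref{Qweak} a term
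\begin{equation}\label{rem}
\prec\|\psi\|_{C^2}\alpha_1^2(\lambda d^2+d+\lambda^{-1})\lesssim\|\psi\|_{C^2}\Lambda^{586-b}\alpha^2 .
\end{equation}

The affine part involves three variations. Since $uh=\partial_t(x-Y)$ and $h=1+v_x$, they are
\begin{gather*}
D\!\int h\,d\fm=-\partial_x\F_1G,\qquad D\!\int hu\,d\fm=\partial_t\F_1G,\\
D\!\int hv\,d\fm=-\partial_x(e^{iS_k}I')-\partial_x(v_k\F_1G)-\F_1G,
\end{gather*}
with $I'$ as in Lemma \ref{linear} for $q=\cQ_k\phi$. By Lemma \ref{inverse}(b) and $K'\ge N$, all terms containing $\F_1G$ contribute less than \eqref{rem}. What is left of \eqref{Qweak} is exactly $\int\psi\,\cK\Theta_k\,dx$, where
\[
\Theta_k=-2\Re\big(\overline G\,\partial_x(e^{iS_k}I')\big)=2\Re\big(\overline{\cQ_k\phi}\,(-i\,\partial_xS_k\,I'-\partial_xI')\big).
\]
Now \eqref{Thetak} follows from \eqref{I1} and Lemma \ref{inverse}(b), the term $\partial_xI'$ being of lower order.

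Finally, fix $t\le\cT$. By Lemma \ref{structure} and \eqref{K2}, the $j$-th $x$-derivative of $Q_k-\cK\Theta_k$ is $\prec\Lambda^C\mu^{j/2}$. Take for $\psi$ a mollifier at the scale $\mu^{-1}$ with many vanishing moments, so that $\|\psi\|_{C^2}\lesssim\mu^3$. Then \eqref{rem} gives the pointwise bound $\Lambda^{736-b}\alpha^2$, which implies \eqref{Qerr}.
\end{proof}

\section{the iteration step}
We need three lemmas on mean errors. The first removes fast oscillations in $s$ by a mean pressure. The second writes a slowly varying error as $\cK\Theta$, and the third produces $\cK\Theta$ by pulses. Recall that the conditions $t\le t_2$ and $s\le t_2$ are equivalent.

\begin{lemma}\label{highpass}
Fix $\vartheta>0$ and let $\kappa'=\kappa\Lambda^\vartheta\le\Lambda^2$. Let $f\in\cM_\kappa(\alpha)$ vanish for $t\le t_2$. Then there are $G_0\in\cM_\kappa(\mu\alpha)$ and a function $f^\flat$ of frequency $\kappa'$ and size $\alpha$, both vanishing for $t\le t_2$, such that
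\[
f+\F_1G_0-f^\flat\in\cM_\kappa(\alpha/\Lambda).
\]
\end{lemma}
\begin{proof}
It suffices to gain the factor $\kappa/\kappa'=\Lambda^{-\vartheta}$, since we can then repeat the construction $\lceil1/\vartheta\rceil$ times and add the results. Choose an integer $M\geq2$ with $\kappa^2(\kappa/\kappa')^{M-2}\le1$. Let $\varphi_1\in C_c^\infty(0,1)$ have integral one and vanishing moments of orders $1,\dots,M-1$. Let $f^\flat$ be the convolution of $f$ in $s$ with $\kappa'\varphi_1(\kappa's)$. Then $f-f^\flat=\partial_s^MW$, where $W$ is the convolution of $f$ with a kernel supported in $[0,1/\kappa']$, and
\begin{equation}\label{W}
\partial_s^j\td^lW\prec\alpha(\kappa')^{j-M}\kappa^l\qquad\text{for }j\le M .
\end{equation}
Put $\bar h=\int h\beta^{-2}d\fm\gtrsim1$ and $G_0=\bar h^{-1}\partial_s^{M+2}W$. Then $G_0\in\cM_\kappa(\mu\alpha)$.

Say that a function has type $(j,n)$ if it is a finite sum of terms $c\,\partial_s^{j'}\td^lW$ with $j'\le j$ and $j'+l\le n$, where $c$ has frequency $\kappa$ and size $\kappa^{n-j'-l}$. By \eqref{coord}, for a term of type $(j,M)$,
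\[
\cA\big(c\,\partial_s^j\td^lW\big)=\beta^2c\,\partial_s^{j+2}\td^lW+\text{type }(j+1,M+2).
\]
So a source of type $(j,M+2)$ with $j\ge2$ is the image of a function of type $(j-2,M)$, up to a source of type $(j-1,M+2)$. Descending induction on $j$ gives
\[
\cA^{-1}G_0=\bar h^{-1}\beta^{-2}\partial_s^MW+\text{type }(M-1,M)+\cA^{-1}\big(\text{type }(1,M+2)\big).
\]
By \eqref{W}, the last two terms are $\prec\alpha\kappa/\kappa'$ and $\prec\alpha\kappa^2(\kappa/\kappa')^{M-1}$. Integrating against $-h\,d\fm$, we obtain $\F_1G_0+f-f^\flat\prec\alpha\kappa/\kappa'$. Lemmas \ref{interp} and \ref{structure} finish the proof.
\end{proof}

\begin{lemma}\label{volterra}
Let $f$ have frequency $\kappa$ and size $\alpha$, and vanish for $t\le t_2$. On $\{t\le7\cT/4\}$ there are functions $\Theta(t,x)$ and $c(t)$, of frequency $\kappa$ and size $\kappa^4\alpha$, which vanish for $t\le t_2$ and satisfy $\cK\Theta=f+c(t)$.
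\end{lemma}
\begin{proof}
By \eqref{K2} and \eqref{H},
\[
(L^0)^4\cK\Theta=3\partial_x\Theta+\int_0^t\big(\partial_t^4H_1\,\partial_x\Theta+\partial_t^4H_0\,\Theta\big)\,dt'.
\]
We seek $\Theta$ with zero mean in $x$, so that it is determined by $\partial_x\Theta$. We require the right-hand side to differ from $(L^0)^4f$ by a function of $t$, that is, we equate their mean-zero parts. This is a Volterra equation of the second kind for $\partial_x\Theta$, with kernels that are bounded and of frequency $\Lambda$. It has a unique solution, which vanishes for $t\le t_2$. Gr\"onwall's inequality and induction on the number of derivatives give the stated bounds. Since $(L^0)^4(\cK\Theta-f)$ depends only on $t$ and $\cK\Theta-f$ vanishes for $t\le t_2$, the function $\cK\Theta-f$ depends only on $t$.
\end{proof}

Call $k$ \emph{active} if its slot lies in $\{s\ge t_2\}$. From now on, sums over $k$ run over the active indices. Note that all slots lie in $\{t\le7\cT/4\}$.

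\begin{lemma}\label{riemann}
Let $\Theta$ have frequency $\kappa$ and size $E$, and vanish for $t\le t_2$. Let $\phi_k,\phi_k'$ have frequency $\kappa$ and sizes $\alpha,\alpha'$ with $\alpha\alpha'\lesssim\Delta E$. Suppose that, for a constant $|E'|\le E$,
\[
\phi_k\phi_k'=\Delta\big(E'+(-1)^k\Theta|_{s=s_k}\big).
\]
Then $\sum_kQ_k(\phi_k,\phi_k')-\cK\Theta\prec\Lambda^{-14}E$ for $t\le\cT$.
\end{lemma}
\begin{proof}
By \eqref{Qerr} it suffices to bound $\cK\partial_s\Upsilon$, where $\Upsilon=\int_0^s(\sum_k\Theta_k-\Theta)\,ds'$. By \eqref{coord}, $\partial_s\Upsilon$ and $\partial_x\partial_s\Upsilon$ are combinations of the functions $(L^0)^j\td^l\Upsilon$, $j+l\le2$, with coefficients bounded in $C^2$. Integrate by parts $j$ times in \eqref{K2}. By \eqref{H} there are no boundary terms, and so
\[
\sup_{t\le\cT}|\cK\partial_s\Upsilon|\lesssim\max_{l\le2}\sup_{t\le\cT}|\td^l\Upsilon| .
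\]
By \eqref{Thetak},
\[
\int\Theta_k\,ds=\Delta\big((-1)^kE'+\Theta|_{s=s_k}\big)+O_\prec(\kappa\mu^{-1/2}\Delta E).
\]
The alternating terms have partial sums at most $\Delta E$. The second terms form a Riemann sum for $\int\Theta\,ds$, with error $\prec\kappa\Delta E$. The incomplete slots at the two ends contribute $\prec\Delta E$. Each derivative $\td$ costs a factor $\kappa$ in these bounds. Thus $\td^l\Upsilon\prec\kappa^3(\Delta+\mu^{-1/2})E\lesssim\Lambda^{-14}E$ for $l\le2$.
\end{proof}

Now we return to the proof of Proposition \ref{step}.

\begin{proof}[Proof of Proposition \ref{step}]
Put $K=(b+51)N'$, so that $(\Lambda')^{-N'}=\Lambda^{-K}$. Put also
\[
E_j=\Lambda^{-N-j},\qquad A=\Lambda^{43}E_0^{1/2}.
\]
By \eqref{param}, for large $\Lambda$,
\begin{equation}\label{small}
\lambda^7E_0\le A,\qquad\lambda^{11}A\le\Lambda^{-1},\qquad A^2/E_0\le\lambda/\Lambda,\qquad\lambda^mA\le\Lambda^{-N/4-1}.
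\end{equation}
Choose integers $j_*$ and $l_*\ge2$, depending only on $m$, with $\lambda^7E_{j_*}\le\Lambda^{-K-1}$ and $(\lambda A)^{l_*}\le\Lambda^{-K-1}$. Let $K'=N+j_*$ and $\kappa_j=\Lambda^{1+j/j_*}$.

\emph{Step 1: the ansatz.} We look for a perturbation
\begin{equation}\label{ansatz}
\begin{gathered}
G=G_0+2\Re\sum_k\Big(e^{iS_k}\cQ_k\phi_k+\sum_{n\ge1}e^{inS_k}r_{k,n}\Big),\\
\phi_k=\big[\Delta\big(\Lambda^9E_0+(-1)^k\Theta|_{s=s_k}\big)\big]^{1/2}.
\end{gathered}
\end{equation}
The number of harmonics $n$ will be bounded in terms of $m$. At stage $j$, with $\kappa=\kappa_j$, we require that $G_0\in\cM_\kappa(\mu E_0)$, that $r_{k,n}\in\cP^k_\kappa(\lambda^7E_0)$ be supported in the $k$-th slot, and that $\Theta$ have frequency $\kappa$ and size $\Lambda^8E_0$. All of these must vanish for $t\le t_2$. Then $\phi_k$ is well defined, with frequency $\kappa$ and size $(\Delta\Lambda^9E_0)^{1/2}$. Hence $\cQ_k\phi_k\in\cP^k_\kappa(A)$, and $G$ has frequency $\lambda$ and size $A$.

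Insert \eqref{ansatz} into the Taylor polynomial of degree $l_*$, and sort the terms by Lemma \ref{structure}. This gives
\begin{equation}\label{error}
\F[P+G]=c(t)+f+2\Re\sum_{k,n}e^{inS_k}f_{k,n}+O_\prec(\Lambda^{-K-1}).
\end{equation}
Here $c(t)$ is a function of frequency $\kappa$ at our disposal, $c+f$ is the sum of $\F[P]$ and the terms in $\cM_\kappa$, and $f_{k,n}\in\cP^k_\kappa$. The function $G$ has fewer than $\lambda$ components. So by \eqref{crude}, a sum of terms of degree $l$ is $\prec\lambda^{2l}$ times the product of the sizes of the factors.

We claim that for $0\le j\le j_*$ the unknowns can be chosen so that $f\in\cM_{\kappa_j}$ vanishes for $t\le t_2$, and
\begin{equation}\label{claim}
f\prec E_j\quad\text{for }t\le\cT'-j/\Lambda,\qquad f_{k,n}\in\cP^k_{\kappa_j}(\lambda^6E_j).
\end{equation}

\emph{Step 2: the case $j=0$.} Take $G_0=r_{k,n}=\Theta=0$ and $c=\int_\T\F[P]\,dx$. By hypothesis, $|\F[P]-c|\le E_0$ for $t\le\cT'$. The linear terms are oscillatory, and they are $\prec E_{j_*}$ by Lemma \ref{inverse}(b). The nonlinear terms are $\prec\lambda^4A^2\le\lambda^5E_0$, and those of degree at least three are $\prec\lambda^6A^3\le E_0$. The quadratic mean terms sum to $\sum_kQ_k(\phi_k,\phi_k)$. This is $\prec\Lambda^{-5}E_0$ for $t\le\cT$, by Lemma \ref{riemann} with $E=E'=\Lambda^9E_0$. With Lemma \ref{interp}, this proves \eqref{claim}.

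\emph{Step 3: from $j$ to $j+1$.} Let $\chi(t)$ be a cutoff of frequency $\Lambda$, equal to $1$ for $t\le\cT'-(j+1)/\Lambda$ and to $0$ for $t\ge\cT'-j/\Lambda$. By Lemma \ref{interp}, $\chi f\in\cM_{\kappa_j}(E_j)$. We choose the increments as follows.

Lemma \ref{highpass}, with $\vartheta=1/j_*$, gives $G_0'\in\cM_{\kappa_j}(\mu E_j)$ and $f^\flat$ such that
\begin{equation}\label{inc1}
\chi f+\F_1G_0'-f^\flat\prec E_{j+1}.
\end{equation}
Lemma \ref{volterra} gives $\Theta'$ and $c'$, of frequency $\kappa_{j+1}$ and size $\Lambda^8E_j$, such that
\begin{equation}\label{inc2}
\cK\Theta'=-f^\flat+c'(t).
\end{equation}
We cut off $c'$ beyond $t=\cT$. Lemma \ref{inverse}(a) gives $r'_{k,n}\in\cP^k_{\kappa_j}(\lambda^7E_j)$ such that $\F_1(r'_{k,n}e^{inS_k})$ cancels $f_{k,n}e^{inS_k}$, up to a term $\prec\lambda^6E_{j+1}$.

Add these increments to $G_0,\Theta,c,r_{k,n}$, and denote the new amplitudes in \eqref{ansatz} by $\phi_k^+$. The requirements of Step 1 still hold, and
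\[
(\phi_k^+-\phi_k)(\phi_k^++\phi_k)=(-1)^k\Delta\,\Theta'|_{s=s_k}.
\]
Thus $\phi_k^+-\phi_k$ has size $\Delta\Lambda^8E_j(\Delta\Lambda^9E_0)^{-1/2}$, and its image under $\cQ_k$ has size $AE_j/E_0$. The linear term generated by this image is $\prec E_{j+1}$ by Lemma \ref{inverse}(b).

Every new nonlinear term contains at least one increment. By \eqref{small}, the terms that are quadratic in the pulses $\cQ_k\phi_k$ change by
\[
O_\prec(\lambda^4A^2E_j/E_0)=O_\prec(\lambda^5E_j).
\]
Each of the remaining terms has an increment of size at most $\lambda^7E_j$ and a factor of size $A$, or an increment of size $AE_j/E_0$ and either a factor of size $\lambda^7E_0$ or two factors of size $A$. Their sum is $\prec\lambda^{11}AE_j\le E_{j+1}$. Hence the new $f_{k,n}$ are $\prec\lambda^6E_{j+1}$, and Lemma \ref{interp} gives the second part of \eqref{claim}.

The mean part of the terms quadratic in the pulses changes by
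\[
\sum_kQ_k(\phi_k^+-\phi_k,\phi_k^++\phi_k)=\cK\Theta'+O_\prec(\Lambda^{-6}E_j)\qquad\text{for }t\le\cT,
\]
by Lemma \ref{riemann} with $E=\Lambda^8E_j$ and $E'=0$. So the new mean error is
\[
f+\F_1G_0'+\cK\Theta'-c'+O_\prec(E_{j+1}).
\]
By \eqref{inc1} and \eqref{inc2}, this is $\prec E_{j+1}$ where $\chi=1$. It belongs to $\cM_{\kappa_{j+1}}$ by Lemma \ref{structure}. It vanishes for $t\le t_2$, because $\F_l$ depends only on the past values of its arguments. The claim is proved.

\emph{Step 4: conclusion.} Take $j=j_*$. By \eqref{error} and \eqref{claim},
\[
\osc\F[P+G]\prec\Lambda^{-K-1}\qquad\text{for }t\le\cT'-j_*/\Lambda .
\]
Multiply $G$ by a fixed cutoff in $t$ that equals $1$ for $t\le\cT$ and vanishes for $t\ge7\cT/4$. This does not change $\F[P+G]$ for $t\le\cT$. Set $P'=\mathcal S_{\Lambda'}(P+G)$. Since $\|P+G\|_{C^{10}}\le1$, the function $P'$ is $\Lambda'$-regular. It vanishes for $t\le t_2$ because $\varphi$ is supported in $[0,\infty)$. Since $P+G$ has frequency $\lambda=2\pi\Lambda'/\Lambda$ and the higher moments of $\varphi$ vanish, $P'-P-G$ is negligible. This proves (2) for large $\Lambda$. Also $\|G\|_{C^m}\prec\lambda^mA$, and \eqref{small} gives (1).

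For the first active index $k$ we have $t_2<s_k<t_1$. At the time $t=s_k$ we have $P=0$, $\tau=0$ and $S_k=\lambda x+\text{const}$. By Lemma \ref{inverse}(b), $G(s_k,\cdot)$ is the product of $\cos S_k$ and a positive function that is at least $\Lambda^{42}E_0^{1/2}$, plus a term that is $o(\Lambda^{42}E_0^{1/2})$. This proves (3).
\end{proof}

\section{Conclusion}
Together with \cite{ILT21}, Theorem \ref{main} shows that the inviscid PEs with rotation are ill-posed in a stronger sense than was known. Smooth solutions can blow up, they can be violently unstable, and they are not determined by their data. The failure of uniqueness already occurs for small, monotone, horizontally homogeneous data, and the competing solutions can be arbitrarily close to each other in $C^\infty$. So a uniqueness theorem for the rotating system needs a hypothesis beyond smoothness, such as the analyticity assumed in \cite{GILT22,KTVZ11}.

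Rotation is usually regarded as stabilizing, but here it is the source of the non-uniqueness, and it enters twice. It turns the profile, which makes the growth rate in \eqref{I0} change sign and allows a pulse to be switched on and off. It also makes the position of a particle depend on its transverse velocity, which is why the kernel $H_1$ in \eqref{H} does not vanish. We make no claim about the case $\Omega=0$.

Our datum is specially constructed. It is flat at $z=0$ and therefore not analytic in $z$. It would be interesting to know whether smooth solutions can branch from analytic data, and in which Gevrey classes uniqueness holds. One may also ask whether the phenomenon survives the addition of vertical viscosity, which does not remove the linear ill-posedness \cite{RE09}.

\end{document}
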